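\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\la{\langle}
\def\ra{\rangle}
\def\les{\lesssim}

\begin{document}

\title[Magnetic dispersive estimates]{Dispersive estimates for magnetic Schr\"odinger and Pauli operators in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $H=(-i\nabla-A)^2+V$ be the Schr\"odinger operator in $\R^2$ with magnetic field $B=\partial_1A_2-\partial_2A_1$ and electric potential $V$. Write $P_{ac}$ for the spectral projection belonging to its absolutely continuous spectrum. This paper is about the bound
\begin{equation}\label{disp}
\|e^{-itH}P_{ac}\|_{1\to\infty}\le C|t|^{-1}.
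\end{equation}
For $B=0$ it is due to Schlag \cite{Sch} when zero energy is regular. Obstructions at zero were studied by Erdo\u gan and Green \cite{EG}; see also \cite{CMY} for endpoint bounds on the wave operators. In a magnetic field, Yajima \cite{Yaj} obtained \eqref{disp} for small $t$. Fanelli, Felli, Fontelos and Primo \cite{FFFP} proved it for all $t$ for scale invariant potentials, where $B$ is a point mass (the Aharonov--Bohm field). For regular decaying fields, Kova\v r\'ik \cite{Kov1,Kov2} found the large time behavior of the Schr\"odinger and Pauli evolutions between weighted $L^2$ spaces; see also \cite{CDY}. In dimension three, $L^1\to L^\infty$ estimates for short range vector potentials were obtained by Beceanu and Kwon \cite{BK}.

To our knowledge, \eqref{disp} has remained open in the plane for nonzero smooth fields of compact support, even when $V=0$. There are two obstacles. A first order perturbation is not small at high energies. Moreover, if the flux
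\[
\alpha=\frac1{2\pi}\int_{\R^2}B(x)\,dx
\]
is nonzero, then $A$ decays no faster than $|x|^{-1}$ in any gauge. We settle the problem under the assumption
\begin{equation}\label{hyp}
B,V\in C_0^\infty(\R^2)\ \text{are real-valued},
\end{equation}
with $A$ any smooth vector potential of $B$. There is no condition on size, symmetry or flux. Our proofs do use the compact support, and fields with tails are not treated here.

Let $\cN$ be the space of bounded solutions of $H\psi=0$. Zero energy is called regular if $\cN=\{0\}$. We begin with that case.

\begin{theorem}\label{T1}
Assume \eqref{hyp}. If zero is regular, then \eqref{disp} holds for all $t\ne0$. If $V\ge0$, then for every field $B$ one has $P_{ac}=I$ and
\[
\|e^{-itH}\|_{1\to\infty}\le C|t|^{-1},\qquad t\neq0.
\]
\end{theorem}

The second result determines the decay rate for all $B$ and $V$ as in \eqref{hyp}. Each nonzero $\psi\in\cN$ has an \emph{order} $\nu(\psi)\in\{|m-\alpha|:m\in\mathbb Z\}$, defined by
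\[
\Big(\int_{S^1}|\psi(r\omega)|^2\,d\omega\Big)^{1/2}\approx r^{-\nu(\psi)}\qquad\text{as } r\to\infty .
\]
Thus $\psi$ is an eigenfunction if $\nu(\psi)>1$, and a resonance otherwise. Put
\[
\gamma=\min\big(\{1\}\cup\{|\nu(\psi)-1|:0\ne\psi\in\cN\}\big),\qquad
\Theta(t)=\begin{cases}|t|^{-\gamma},&\gamma>0,\\ 1/\log|t|,&\gamma=0.\end{cases}
\]

\begin{theorem}\label{T2}
Assume \eqref{hyp}. Then \eqref{disp} holds for $0<|t|\le2$, and
\[
\|e^{-itH}P_{ac}\|_{1\to\infty}\le C\,\Theta(t)\qquad\text{for }|t|\ge2 .
\]
If $\gamma<1$, then $\limsup_{t\to\infty}\Theta(t)^{-1}\|e^{-itH}P_{ac}\|_{1\to\infty}>0$. In particular, \eqref{disp} holds for all $t\neq0$ if and only if no $\psi\in\cN$ has order in $(0,2)$.
\end{theorem}

For the Pauli operator $\mathcal P=(\sigma\cdot(-i\nabla-A))^2$ the zero energy solutions are known explicitly, and the rate depends on the flux alone. In weighted $L^2$ spaces such a dependence was found in \cite{Kov2}.

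\begin{cor}\label{C3}
Let $B\in C_0^\infty(\R^2)$ be real-valued. The conclusions of Theorem~\ref{T2} hold for $\mathcal P$ with $\gamma=\operatorname{dist}(|\alpha|,\{1,2,3,\dots\})$. In particular, $\mathcal P$ satisfies \eqref{disp} if and only if $\alpha=0$.
\end{cor}

At low energies we follow the plan of Erdo\u gan and Schlag \cite{ES}. The resolvent is reduced to a Fredholm family, that family is inverted at the threshold by the lemma of Jensen and Nenciu \cite{JN}, and the result is inserted into Stone's formula with bounds uniform in $x$ and $y$. Here the Fredholm family comes from the exterior Dirichlet-to-Neumann map, and its singularities involve powers of $\lambda$ that depend on $\alpha$. At high energies we join the magnetic phase factor used by Cornean and Nenciu \cite{CN} to the Aharonov--Bohm resolvent, by a gluing of the kind familiar from black box scattering \cite{DZ}.

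\section{The scalar operator}

We write $\Pi=-i\nabla-A$ and $\la x\ra=(1+|x|^2)^{1/2}$, use polar coordinates $(r,\theta)$, and denote the Hankel function of the first kind by $h_\nu$. Implicit constants may depend on $B$ and $V$.

A change of gauge does not affect the modulus of any kernel, and a dilation only rescales time. So we may assume that $B$ and $V$ are supported in the open unit disc $\D$, and that $A=\alpha\nabla\theta$ for $r\ge1$. For $r\ge 1$ the operator $H$ then agrees with the Aharonov--Bohm operator
\[
H_\alpha=-\partial_r^2-r^{-1}\partial_r+r^{-2}(-i\partial_\theta-\alpha)^2 ,
\]
which we take in its Friedrichs realization. On the mode $e^{im\theta}$ this is the Bessel operator of order $\nu_m=|m-\alpha|$.

For $\Im\lambda>0$ let $R(\lambda)=(H-\lambda^2)^{-1}$ and $R_\alpha(\lambda)=(H_\alpha-\lambda^2)^{-1}$. The free resolvent has kernel $G_\lambda(|x-y|)$, where
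\begin{equation}\label{free}
G_\lambda(\rho)=\tfrac i4h_0(\lambda\rho)=e^{i\lambda\rho}g(\lambda\rho),\qquad
|g^{(j)}(\zeta)|\les_j|\zeta|^{-\frac12-j}\quad(|\arg\zeta|\le\tfrac\pi2).
\end{equation}
Fix an even function $\chi\in C_0^\infty(-2,2)$ which equals $1$ on $[-1,1]$. Let $\vartheta=\vartheta(x,y)\in(-\pi,\pi)$ be the angle from $y$ to $x$. We ignore the null set where it is undefined.

\begin{lemma}\label{AB}
\textup{(a)} $\|e^{-itH_\alpha}\chi(\sqrt{H_\alpha}/\Lambda)\|_{1\to\infty}\les|t|^{-1}$, uniformly in $\Lambda>0$.

\textup{(b)} With $r=|x|$ and $r'=|y|$,
\begin{equation}\label{ABsplit}
R_\alpha(\lambda)(x,y)=e^{i\alpha\vartheta}G_\lambda(|x-y|)+e^{i\lambda(r+r')}D(\lambda;r,r',\vartheta).
\end{equation}
The function $D$ is symmetric in $r,r'$ and continues analytically to $|\arg\lambda|<\pi/8$. There it satisfies $|\partial_r^jD|\les_jr^{-j}|\lambda(r+r')|^{-1/2}$, uniformly in $\vartheta$.
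\end{lemma}

\begin{proof}
Write $\alpha=k+\beta$ with $k\in\mathbb Z$ and $0\le\beta<1$. The heat kernel of $H_\alpha$ is $(4\pi t)^{-1}e^{-(r^2+r'^2)/4t}\sum_mI_{\nu_m}(rr'/2t)e^{im\vartheta}$. Insert
\[
I_\nu(z)=\frac1\pi\int_0^\pi e^{z\cos s}\cos\nu s\,ds-\frac{\sin\nu\pi}{\pi}\int_0^\infty e^{-z\cosh s-\nu s}\,ds,
\]
sum over $m$, and take the Laplace transform in $t$. This gives the known formula (see \cite{Sto,FZZ})
\begin{equation}\label{ABformula}
R_\alpha(\lambda)(x,y)=e^{i\alpha\vartheta}G_\lambda(|x-y|)+\int_0^\infty G_\lambda(n(v))\,\omega(v)\,dv,
\end{equation}
where $n(v)^2=(r+r')^2+2rr'v$ and
\[
\omega(v)=-\frac{\sin\pi\beta}{\pi}\,e^{ik\vartheta}\,\frac{e^{i\vartheta}\cosh\beta s+\cosh(1-\beta)s}{(\cosh s+\cos\vartheta)\sinh s},\qquad \cosh s=1+v .
\]
If $\beta=0$ there is no integral. Otherwise $\omega$ is analytic in the closed first quadrant, except at $0$. With $\delta=\pi-|\vartheta|$ it satisfies there
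\[
|\omega(v)|\les\frac{|v|+\del`}{(|v|+\delta^2)|v|^{1/2}}\ \ (|v|\le1),\qquad |\omega(v)|\les|v|^{-1-\min(\beta,1-\beta)}\ \ (|v|\ge1).
\]
Hence $\omega$ is integrable on both edges of the quadrant, uniformly in $\vartheta$.

By \eqref{ABformula} and Stone's formula, the kernel in (a) is an average of values of the kernel of $e^{it\Delta}\chi(\sqrt{-\Delta}/\Lambda)$ against a measure of uniformly bounded variation. This proves (a).

For (b), let $0\le\arg\lambda<\pi/8$ and rotate the contour to $v\in i\R_+$. Then
\[
D=\int_0^{i\infty}e^{i\lambda\tau}g(\lambda n)\,\omega(v)\,dv,\qquad \tau=n-r-r'=\frac{2rr'v}{n+r+r'} .
\]
Now allow $|\arg\lambda|<\pi/8$ and $|\arg r|<\pi/32$. We have $\arg\tau\in[3\pi/16,9\pi/16]$, so that $|e^{i\lambda\tau}|\le1$. Also $|n|\gtrsim|r|+r'$ and $|\arg(\lambda n)|\le\pi/2$. Thus $D$ is analytic and $O(|\lambda(r+r')|^{-1/2})$, and Cauchy's inequalities in $r$ complete the proof.
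\end{proof}

We shall see below that $P_{ac}=1_{(0,\infty)}(H)$. Define
\[
K_t=e^{-itH}\chi(\sqrt H/\lambda_1)P_{ac}.
\]
The following theorem is proved in Section~\ref{S:high}.

\begin{theorem}\label{high}
There is $\lambda_1\ge20$ such that for every $T>0$
\[
\|e^{-itH}P_{ac}-K_t\|_{1\to\infty}\le C_T|t|^{-1},\qquad|t|\ge T.
\]
\end{theorem}

For small times we quote Yajima \cite{Yaj}. Suppose that a smooth vector potential $A(t,x)$ and its field satisfy $|\partial_x^\mu A|+|\partial_x^\mu\partial_tA|\le C_\mu$ and $|\partial_x^\mu B|\le C_\mu\la x\ra^{-1-\epsilon}$ for $|\mu|\ge1$. Then on some interval $0<|t|\le T$ the propagator of $(-i\nabla-A(t))^2$ in $\R^2$ has a kernel of size $O(|t|^{-1})$. The gauge factor $e^{-itV}$ turns $H$ into $(-i\nabla-A-t\nabla V)^2$, so this applies to $e^{-itH}$.

Furthermore, $e^{-itH}(I-P_{ac})$ is uniformly bounded from $L^1$ to $L^\infty$. Indeed, it equals $e^{-H}F(H)e^{-H}$ with $|F|\le1$, and $e^{-H}$ maps $L^1\to L^2$ and $L^2\to L^\infty$ by the diamagnetic inequality. So \eqref{disp} holds for $0<|t|\le T$, and it remains to estimate $K_t$.

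\subsection{The resolvent near zero energy}

Nothing in this subsection depends on the size of $\lambda_1$. We work in the sector
\[
Z=\{\lambda:0<|\lambda|<4\lambda_1,\ |\arg\lambda|<\epsilon\}.
\]

\begin{lemma}\label{bessel}
If $\epsilon$ is small, then no $h_{\nu_m}$ vanishes on $Z$, and the following hold for $\lambda\in Z$ and $\nu\in\{\nu_m\}$.

\textup{(i)} For fixed $\nu>0$ we have $|h_\nu(\lambda)|\approx|\lambda|^{-\nu}$, while $|h_0(\lambda)|\approx\log(e+|\lambda|^{-1})$. If $\nu_k\ge\nu$, then $|h_{\nu_k}(\lambda)|^{-1}\les_\nu2^{-|k|}|h_\nu(\lambda)|^{-1}$.

\textup{(ii)} Uniformly in $\nu$ and $r\ge1$,
\[
|e^{-i\lambda r}h_\nu(\lambda r)/h_\nu(\lambda)|\les\min(r,2)^{-\nu}(1+|\lambda|r)^{-1/2}.
\]

\textup{(iii)} Let $d_\nu(\lambda)=-\lambda h_{\nu-1}(\lambda)/h_\nu(\lambda)$. As $\lambda\to0$,
\[
d_\nu(\lambda)\sim\begin{cases}1/\log(1/\lambda),&\nu=0,\\ c_\nu\lambda^{2\nu}\ \text{with } c_\nu\ne0,&0<\nu<1,\\ -\lambda^2\log(1/\lambda),&\nu=1,\\ -\lambda^2/(2\nu-2),&\nu>1.\end{cases}
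\]
Moreover, $|d_\nu(\lambda)|\les|\lambda|^2/\nu$ uniformly for $\nu>1$.

\textup{(iv)} For $s>0$ we can write $J_\nu(s)=e^{is}a_\nu^+(s)+e^{-is}a_\nu^-(s)$, where $|\partial_s^ja_\nu^\pm|\les(1+\nu)^5s^{-j}(1+s)^{-1/2}$ for $j\le2$.
\end{lemma}

\begin{proof}
For finitely many $\nu$, all of this follows from the classical asymptotics at $0$ and $\infty$ and the absence of positive zeros \cite{Wat}. For large $\nu$ we use Hankel's integral
\begin{equation}\label{hankel}
h_\nu(\zeta)=-\frac i\pi\,\Gamma(\nu)\Big(\frac2\zeta\Big)^{\nu}\frac{e^{i\zeta}}{\Gamma(2\nu)}\int_0^\infty e^{-u}u^{\nu-\frac12}(u-2i\zeta)^{\nu-\frac12}\,du .
\end{equation}
It gives $h_\nu(\lambda)=-\frac i\pi\Gamma(\nu)(2/\lambda)^\nu(1+o(1))$ as $\nu\to\infty$, uniformly on $Z$. This implies the nonvanishing, (i) and (iii). Part (ii) follows from \eqref{hankel} and the inequalities
\begin{gather*}
r^{-\nu}|u-2i\lambda r|^{\nu-\frac12}\le r^{-\frac12}\min(r,2)^{\frac12-\nu}(u+4|\lambda|)^{\nu-\frac12},\\
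\int_0^\infty e^{-u}(u+a)^{2\nu-1}\,du\le e^a\,\Gamma(2\nu)\qquad(a\ge0).
\end{gather*}

For (iv), make a smooth cut at $s\approx(1+\nu)^2$. Below the cut, $J_\nu$ and its first two derivatives are bounded by $1$. Above it, write $J_\nu=\Re h_\nu$. If $|\zeta|\ge(1+\nu)^2/2$ and $|\arg\zeta|\le\pi/8$, then $|1+iu/2\zeta|^{\nu-1/2}\le e^{u/(1+\nu)}$. So \eqref{hankel} gives $|e^{-i\zeta}h_\nu(\zeta)|\les|\zeta|^{-1/2}$ uniformly in $\nu$, and Cauchy's inequalities bound the derivatives.
\end{proof}

Let $X=H^1(\D)$, with scalar product $(\cdot,\cdot)$ and norm $\|\cdot\|$. For $u\in X$ let $u_m$ be the Fourier coefficients of its trace on $r=1$. Define bounded operators $M(\lambda)=M_0+M_1(\lambda)$ on $X$ by
\begin{align*}
(M_0u,v)&=\int_\D\big(\Pi u\cdot\overline{\Pi v}+Vu\bar v\big)\,dx+2\pi\sum_m\nu_mu_m\bar v_m,\\
(M_1(\lambda)u,v)&=-\lambda^2\int_\D u\bar v\,dx+2\pi\sum_md_{\nu_m}(\lambda)u_m\bar v_m .
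\end{align*}
The operator $M_0$ is self-adjoint, and it is a compact perturbation of a coercive operator. The operator $M_1(\lambda)$ is compact and analytic in $Z$, and $\|M_1(\lambda)\|\to0$ as $\lambda\to0$.

Call a function outgoing if it equals $\sum c_mh_{\nu_m}(\lambda r)e^{im\theta}$ for large $r$. We have $\nu+d_\nu=-\lambda h_\nu'/h_\nu$. Therefore, if $f\in L^2(\D)$, the restrictions to $\D$ of the outgoing solutions of $(H-\lambda^2)u=f$ are exactly the solutions of $(M(\lambda)u,v)=\int f\bar v$, $v\in X$.

For $\lambda>0$ the Wronskian gives $\Im d_\nu=-2/(\pi|h_\nu(\lambda)|^2)<0$. Hence $M(\lambda)u=0$ forces all $u_m$ to vanish, and then $u=0$ by unique continuation. So $M(\lambda)$ is invertible. The same argument applies on any larger disc. It shows that on compactly supported data $R(\lambda)$ extends continuously to $\lambda>0$, where it gives the outgoing solution. The negative spectrum of $H$ is discrete, and we conclude that $P_{ac}=1_{(0,\infty)}(H)$.

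A bounded solution of $H\psi=0$ has the form
\[
\psi=\sum_m\psi_mr^{-\nu_m}e^{im\theta}\qquad\text{for } r\ge1 .
\]
So restriction to $\D$ identifies $\cN$ with the finite dimensional space $\ker M_0$, and $\nu(\psi)=\min\{\nu_m:\psi_m\ne0\}$. Choose a basis $\psi^1,\dots,\psi^n$ of $\cN$ such that, for each $\nu$, the elements of $\cN$ of order at least $\nu$ are combinations of the basis vectors of order at least $\nu$. Put
\[
\delta_\nu(\lambda)=d_\nu(\lambda)\quad(\nu\le1),\qquad\delta_\nu(\lambda)=-\lambda^2\quad(\nu>1).
\]
We invert $M(\lambda)$ by means of the following fact.

\begin{lemma}[{\cite[Lemma 2.1]{JN}}]\label{JNlemma}
Let $M$ be a bounded operator on a Hilbert space $X$, and let $S$ be a projection such that $Y=(M+S)^{-1}$ exists. Then $M$ is invertible if and only if $m=S-SYS$ is invertible on $SX$. In that case $M^{-1}=Y+YSm^{-1}SY$.
\end{lemma}

In \cite{JN} and \cite{ES} this lemma is iterated, once for each type of singularity. We apply it only once, and then divide each row of $m$ by its own scale.

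\begin{lemma}\label{invert}
For small $\lambda\in Z$ the operator $M(\lambda)$ is invertible, and
\[
\|M(\lambda)^{-1}e\|\les\|e\|+\max_j\frac{|(e,\psi^j)|}{|\delta_{\nu(\psi^j)}(\lambda)|},\qquad e\in X .
\]
\end{lemma}

\begin{proof}
Let $\psi\in\cN$ have order $\nu$. By Lemma~\ref{bessel}(iii), as $\lambda\to0$,
\begin{equation}\label{rows}
\delta_\nu(\lambda)^{-1}(M_1(\lambda)u,\psi)\to L_\psi(u)\qquad\text{uniformly for }\|u\|\le1,
\end{equation}
where
\[
L_\psi(u)=\begin{cases}2\pi\sum_{\nu_m=\nu}u_m\bar\psi_m,&\nu\le1,\\[1mm]
\int_\D u\bar\psi\,dx+2\pi\sum_{\nu_m>1}\dfrac{u_m\bar\psi_m}{2\nu_m-2},&\nu>1.\end{cases}
\]
We claim that $u\mapsto(L_{\psi^j}(u))_{j}$ is injective on $\cN$. Let $u=\sum c_j\psi^j\ne0$ have order $\nu$, so that only basis vectors of order at least $\nu$ occur. If $\nu\le1$, then
\[
\sum_{\nu(\psi^j)=\nu}\bar c_jL_{\psi^j}(u)=2\pi\sum_{\nu_m=\nu}|u_m|^2>0 .
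\]
If $\nu>1$, then $\sum_j\bar c_jL_{\psi^j}(u)=\int_{\R^2}|u|^2dx>0$. The claim follows.

Let $S$ be the orthogonal projection onto $\ker M_0$. For small $\lambda$ the operator $Y=(M(\lambda)+S)^{-1}$ exists. It converges to $(M_0+S)^{-1}$, which is the identity on $SX$. From $SM_0=0$ we obtain
\[
SY=S-SM_1Y,\qquad m=SM_1YS .
\]
By \eqref{rows}, the map $u\mapsto(\delta_{\nu(\psi^j)}^{-1}(mu,\psi^j))_j$ on $SX$ converges to the bijection in the claim. So $m$ is invertible for small $\lambda$, and
\[
\|m^{-1}f\|\les\max_j|\delta_{\nu(\psi^j)}|^{-1}|(f,\psi^j)|,\qquad f\in SX .
\]
For $f=SYe$, \eqref{rows} gives $(f,\psi^j)=(e,\psi^j)+O(|\delta_{\nu(\psi^j)}|\,\|e\|)$. Now apply Lemma~\ref{JNlemma}.
\end{proof}

After decreasing $\epsilon$, we may assume that $M(\lambda)^{-1}$ exists on all of $Z$ and is bounded away from $\lambda=0$.

\subsection{Dispersive estimate when zero is regular}

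Put $j_k(\lambda,x)=J_{\nu_k}(\lambda r)e^{ik\theta}$. Let $\phi_k(\lambda,x)$ be the solution of $(H-\lambda^2)\phi_k=0$ for which $s_k=\phi_k-j_k$ is outgoing. Define $e_k\in X$ by $(e_k,v)=\bar v_k$, so that $\|e_k\|\les1$. Matching at $r=1$ and using $J_\nu h_\nu'-J_\nu'h_\nu=2i/(\pi\lambda)$, we find
\begin{align}
\phi_k&=-4i\,h_{\nu_k}(\lambda)^{-1}M(\lambda)^{-1}e_k&&\text{in }\D,\label{phiin}\\
s_k&=\sum_m(s_k)_m\frac{h_{\nu_m}(\lambda r)}{h_{\nu_m}(\lambda)}e^{im\theta}&&\text{for }r\ge1.\label{phiout}
\end{align}

Let $\lambda>0$, let $f\in L^2$ have compact support, and let $u=(H-\lambda^2+i0)^{-1}f$. For large $r$ we have $u=\sum c_m\overline{h_{\nu_m}(\lambda r)}e^{im\theta}$. Green's formula on a large disc, applied to the pairs $(u,u)$ and $(u,\phi_k)$, gives $|\Im\la u,f\ra|=4\sum|c_m|^2$ and $|\la f,\phi_k\ra|=4|c_k|$. Consequently
\begin{equation}\label{density}
\Im\la R(\lambda)f,f\ra=\tfrac14\sum_k|\la f,\phi_k\ra|^2 ,
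\end{equation}
and Stone's formula becomes
\begin{equation}\label{Kt}
K_t(x,y)=\frac1{2\pi}\int_0^\infty e^{-it\lambda^2}\lambda\,\chi(\lambda/\lambda_1)\sum_k\phi_k(\lambda,x)\overline{\phi_k(\lambda,y)}\,d\lambda .
\end{equation}
The next lemma is stated with a weight, so that it also serves in the general case.

\begin{lemma}\label{low}
Let $W>0$ be nonincreasing on $(0,\infty)$, with $W(\lambda/2)\les W(\lambda)$ and $\lambda W^2\in L^1(0,1)$. Suppose that $\|\phi_k(\lambda)\|\les2^{-|k|}W(|\lambda|)$ on $Z$ for all $k$. Then $\|K_t\|_{1\to\infty}\les|t|^{-1}$ for $0<|t|\le2$, and
\[
\|K_t\|_{1\to\infty}\les\int_0^{|t|^{-1/2}}\lambda W(\lambda)^2\,d\lambda\qquad\text{for }|t|\ge2 .
\]
\end{lemma}

\begin{proof}
Note that $W\gtrsim1$ on $(0,4\lambda_1]$. The bound $|J_\nu(\zeta)|\le|\zeta/2|^\nu e^{|\Im\zeta|}/\Gamma(\nu+1)$ gives $|j_k|\les2^{-|k|}$ for $r\le3$. By \eqref{phiout} and Lemma~\ref{bessel}(ii), the $L^2$ norm of $\phi_k$ on $r\le3$ is $\les2^{-|k|}W$. Elliptic regularity turns this into a pointwise bound on $r\le2$. For $r\ge2$ we sum \eqref{phiout} directly, using Lemma~\ref{bessel}(ii) again. Hence, for all $x\in\R^2$ and $\lambda\in Z$,
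\[
|e^{-i\lambda|x|}s_k(\lambda,x)|\les2^{-|k|}W(|\lambda|)(1+|\lambda||x|)^{-1/2}.
\]
By Cauchy's inequalities, each $\lambda$-derivative on $(0,2\lambda_1]$ costs a factor $\lambda^{-1}$.

Substitute $\phi_k=j_k+s_k$ in \eqref{Kt}. The sum $\sum j_k\bar j_k$ produces the kernel in Lemma~\ref{AB}(a), which is $O(|t|^{-1})$. By Lemma~\ref{bessel}(iv), the rest is a sum of four integrals
\[
\int_0^\infty e^{-it\lambda^2+i\rho\lambda}\lambda\,b(\lambda)\,d\lambda,\qquad\rho=\pm|x|\pm|y|,
\]
where $b$ is supported in $\lambda\le2\lambda_1$ and
\[
|b^{(j)}(\lambda)|\les\lambda^{-j}W(\lambda)^2(1+\lambda|\rho|)^{-1/2},\qquad j\le2 .
\]
These integrals are bounded, which settles the case $|t|\le2$.

Let $|t|\ge2$. On $\lambda\les|t|^{-1/2}$ take absolute values, and split the remaining range smoothly into dyadic pieces $\lambda\approx\Lambda\ge|t|^{-1/2}$. For the boundedly many $\Lambda\approx|\rho/t|$, van der Corput's lemma gives
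\[
|t|^{-1/2}\Lambda W(\Lambda)^2(\Lambda|\rho|)^{-1/2}\approx|t|^{-1}W(\Lambda)^2 .
\]
On every other piece the derivative of the phase has size $\gtrsim|t|\Lambda$, and two integrations by parts give $\Lambda^2W(\Lambda)^2(|t|\Lambda^2)^{-2}$. The sum over $\Lambda$ is therefore $\les|t|^{-1}W(|t|^{-1/2})^2$. Since $W$ is nonincreasing, this is dominated by the integral in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
If $\cN=\{0\}$, then $M(\lambda)^{-1}$ is bounded on $Z$. By \eqref{phiin} and Lemma~\ref{bessel}(i), Lemma~\ref{low} applies with $W=1$. Together with Theorem~\ref{high} and the small time bound, this gives \eqref{disp}.

Now let $V\ge0$. We may assume that $B$ and $V$ do not both vanish identically. If $\psi\in\cN$, then $(M_0\psi,\psi)=0$, so $\Pi\psi=0$ and $V\psi=0$ in $\D$. It follows that $|\psi|$ is constant in $\D$, and that $iB\psi=[\Pi_1,\Pi_2]\psi=0$. Hence $\psi=0$. So zero is regular, and since $H\ge0$ we also have $P_{ac}=I$.
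\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let
\[
W(\lambda)=\lambda^{\gamma-1}\quad(\gamma>0),\qquad W(\lambda)=\frac1{\lambda\log(e+1/\lambda)}\quad(\gamma=0).
\]
By Lemma~\ref{bessel}, for small $\lambda\in Z$,
\begin{equation}\label{scales}
|h_\nu(\lambda)\delta_\nu(\lambda)|^{-1}\approx
\begin{cases}|\lambda|^{|\nu-1|-1},&\nu\ne1,\\ \big(|\lambda|\log(1/|\lambda|)\big)^{-1},&\nu=1.\end{cases}
\end{equation}
If $\psi^j$ has order $\nu$, then $(e_k,\psi^j)=0$ unless $\nu_k\ge\nu$. Therefore \eqref{phiin}, Lemma~\ref{invert} and Lemma~\ref{bessel}(i) give, for small $\lambda$,
\[
\|\phi_k\|\les2^{-|k|}\Big(1+\max_j|h_{\nu(\psi^j)}\delta_{\nu(\psi^j)}|^{-1}\Big)\les2^{-|k|}W(|\lambda|).
\]
The final bound persists on all of $Z$. Since $\int_0^{|t|^{-1/2}}\lambda W^2d\lambda\approx\Theta(t)$, the upper bounds follow from Lemma~\ref{low}, Theorem~\ref{high} and the small time bound.

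Suppose now that $\gamma<1$. Choose $\psi\in\cN$ of order $\nu$ with $|\nu-1|=\gamma$, and $k$ with $\nu_k=\nu$ and $\psi_k\ne0$. Since $M_0\psi=0$, \eqref{phiin} gives
\[
(M_1(\lambda)\phi_k,\psi)=-4i\,\bar\psi_k/h_\nu(\lambda).
\]
By \eqref{rows} the left side is $O(|\delta_\nu|\,\|\phi_k\|)$. So \eqref{scales} shows that $\|\phi_k\|\gtrsim W(\lambda)$, which tends to infinity as $\lambda\downarrow0$. Moreover,
\[
M_0\phi_k=-M_1\phi_k+O(1)=o(\|\phi_k\|),
\]
so the distance from $\phi_k/\|\phi_k\|$ to $\ker M_0$ tends to zero. With $f_j=1_\D\psi^j$ we obtain
\[
\sum_j|\la f_j,\phi_k\ra|^2\gtrsim W(\lambda)^2\qquad\text{for small }\lambda>0 .
\]

Let $\mu$ be the sum of the spectral measures of the vectors $P_{ac}f_j$. By \eqref{density}, $\mu([0,1/T])\gtrsim\Theta(T)$ for large $T$. On the other hand, positivity of the Fej\'er kernel gives
\[
\mu([0,1/T])\les\frac1T\int_0^T|\hat\mu(t)|\,dt,\qquad|\hat\mu(t)|\les\min\big(1,\|e^{-itH}P_{ac}\|_{1\to\infty}\big).
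\]
If the norm were $o(\Theta(t))$, this average would be $o(\Theta(T))$, because $\gamma<1$. That is a contradiction.
\end{proof}

\section{High energies}\label{S:high}

Let $\Sigma=\{\Re\lambda\ge\lambda_1/2,\ |\Im\lambda|\le1\}$. It lies in the sector of Lemma~\ref{AB}(b). Define
\[
\Phi(x,y)=\int_0^1A(y+s(x-y))\cdot(x-y)\,ds,\qquad w_y(x)=e^{i\Phi(x,y)}G_\lambda(|x-y|).
\]

\begin{prop}\label{structure}
If $\lambda_1$ is large, then for $|x|\le|y|$ and $\lambda\in\Sigma$ with $\Im\lambda\ge0$,
\[
R(\lambda)(x,y)=c_1w_y(x)+c_2R_\alpha(\lambda)(x,y)+e^{i\lambda(|x|+|y|)}b_{x,y}(\lambda).
\]
Here $c_1,c_2\in[0,1]$ depend only on $|x|$ and $|y|$. The function $b_{x,y}$ is analytic in $\Sigma$, and $|b_{x,y}(\lambda)|\les(|\lambda|\la y\ra)^{-1/2}$ there.
\end{prop}

\subsection{The parametrix}

A direct computation gives
\[
a(z,y):=A(z)-\nabla_z\Phi(z,y)=(z-y)^\perp\int_0^1sB(y+s(z-y))\,ds,
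\]
where $z^\perp=(-z_2,z_1)$. The integrand is supported on a set of measure at most $\min(1,2/|z-y|)$. So $a$, $\nabla_z\Phi$ and all their $z$-derivatives are bounded uniformly in $z$ and $y$. Since $a\cdot\nabla_zG_\lambda(|z-y|)=0$, the first order term cancels, and
\begin{equation}\label{phase}
(H-\lambda^2)w_y=\delta_y+q_yw_y,\qquad q_y=i\operatorname{div}a+|a|^2+V=O(1).
\end{equation}
The error $q_yw_y$ is not compactly supported, so $w_y$ has to be cut off.

Fix $x$. For each $y$ let $L$ be the smallest of $10,20,30$ whose distance from both $|x|$ and $|y|$ is at least $3$. Let $\eta$ be a smooth radial cutoff which is $1$ for $|z|\le L$ and $0$ for $|z|\ge L+1$. On the annulus $\cA=\{L\le|z|\le L+1\}$ we have
\[
|z-x|\approx\la x\ra,\qquad|z-y|\approx\la y\ra .
\]
From now on $\partial_r$ denotes the radial derivative in $z$. As $A$ is tangential on $\cA$, we have $[H,\eta]=-2(\partial_r\eta)\partial_r-\Delta\eta$. By \eqref{free},
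\begin{equation}\label{source}
f_y:=[H,\eta]w_y=e^{i\lambda|z-y|}F_y(z),\qquad|\nabla^jF_y|\les_j|\lambda|^{1/2}\la y\ra^{-1/2},
\end{equation}
and $F_y$ is supported in $\cA$.

Let $\eta_0$ be a smooth radial cutoff which is $1$ for $|z|\le1$ and $0$ for $|z|\ge2$. Put
\begin{align*}
v_y&=(1-\eta(y))R_\alpha(\lambda)(\cdot,y)-R_\alpha(\lambda)f_y,\\
P(\cdot,y)&=\eta w_y+(1-\eta_0)v_y .
\end{align*}
Since $\eta(y)\in\{0,1\}$ and $H=H_\alpha$ for $r\ge1$, \eqref{phase} gives
\begin{equation}\label{param}
(H-\lambda^2)P(\cdot,y)=\delta_y+E(\cdot,y),\qquad E(\cdot,y)=\eta q_yw_y-[H,\eta_0]v_y .
\end{equation}
The function $E(\cdot,y)$ is supported in $\Omega=\{|z|\le31\}$. By Lemma~\ref{AB}(b), all these objects and identities continue analytically to $\Sigma$.

We shall use repeatedly that $|e^{i\lambda\rho}|\approx|e^{i\lambda\rho'}|$ on $\Sigma$ whenever $\rho-\rho'$ is real and bounded. The source $f_y$ is larger than $w_y$ by a factor $|\lambda|$. The point of the next lemma is that it sends almost nothing back towards the support of $B$.

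\begin{lemma}\label{error}
For $\lambda\in\Sigma$ and all $y$, we have $\|E(\cdot,y)\|_2\les|e^{i\lambda|y|}|\,(|\lambda|\la y\ra)^{-1/2}$.
\end{lemma}

\begin{proof}
The term $\eta q_yw_y$ obeys this bound by \eqref{free}. For the other term we show that, for $|z'|\le3$,
\begin{equation}\label{extinct}
|v_y(z')|\les|\lambda|^{-2}|e^{i\lambda|y|}|\,\la y\ra^{-1/2}.
\end{equation}
This suffices. Indeed, $(H_\alpha-\lambda^2)v_y=0$ on $1/2<|z'|<3$, so by Caccioppoli's inequality the gradient of $v_y$ on $1\le|z'|\le2$ costs only one factor $|\lambda|$ in $L^2$.

Call a function on $\cA$ \emph{good} if it has the form $e^{i\lambda p}F$, where, on almost every ray from the origin and uniformly in the ray:
\begin{itemize}
\item $p$ is real, $p-|y|$ and its radial derivatives are bounded, and $\partial_rp\ge c>0$ on the support of $F$;
\item $F$ is supported in $\cA$, and $|\partial_r^jF|\les_j|\lambda|^{1/2}\la y\ra^{-1/2}$ for all $j$.
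\end{itemize}
For $|z'|\le3$ and $z\in\cA$, both phases $|z'-z|$ and $|z'|+|z|$ in \eqref{ABsplit} have radial derivative bounded below by a positive constant. The angle $\vartheta(z',z)$ is constant on rays. Two integrations by parts in $|z|$ therefore show that $R_\alpha(\lambda)$ maps a good function to a function satisfying \eqref{extinct}.

If $|y|\le L-3$, then $v_y=-R_\alpha f_y$. Here $f_y$ is good, because $\partial_r|z-y|\ge(|z|-|y|)/(|z|+|y|)$.

Let $|y|\ge L+3$, and put $u=R_\alpha(\cdot,y)$. Since $(H_\alpha-\lambda^2)(\eta u)=[H,\eta]u$, we have $\eta u=R_\alpha[H,\eta]u$. Hence
\[
v_y=R_\alpha[H,\eta](u-w_y)\qquad\text{on }|z'|\le L .
\]
By \eqref{ABsplit},
\[
u-w_y=\big(e^{i\alpha\vartheta(z,y)}-e^{i\Phi(z,y)}\big)G_\lambda(|z-y|)+e^{i\lambda(|z|+|y|)}D .
\]
The operator $[H,\eta]$ involves only radial derivatives, and it turns the second term into a good function. If the segment from $y$ to $z$ misses $\D$, then $\Phi=\alpha\vartheta$ and the first term vanishes. If the segment contains a point $z_0\in\D$, then
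\[
\partial_r|z-y|=\frac{z}{|z|}\cdot\frac{z-z_0}{|z-z_0|}\ge\frac{|z|-1}{|z|+1}\ge\frac12 .
\]
So the first term also gives a good function.
\end{proof}

Taking absolute values in $R_\alpha f_y$ loses half a power of $\lambda$. The following lemma recovers it.

\begin{lemma}\label{kirchhoff}
For $\lambda\in\Sigma$ and $|x|\le|y|$,
\[
|R_\alpha(\lambda)f_y(x)|\les|e^{i\lambda(|x|+|y|)}|\,(|\lambda|\la y\ra)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\kappa=\la x\ra$ and $\rho(z)=|z-x|+|z-y|$. On $\cA$ we have $|\nabla^2\rho|\les\kappa^{-1}$. We first show that
\begin{equation}\label{sublevel}
\int_\cA\frac{dz}{1+\kappa|\lambda||\nabla\rho|^2}\les\Big(\frac\kappa{|\lambda|}\Big)^{1/2}.
\end{equation}
Let $\varphi$ be the angle at $z$ of the triangle with vertices $x,z,y$. Then $|\nabla\rho|=2\cos(\varphi/2)\ge\sin\varphi$. If $|\nabla\rho|\le s\le1$, then $\varphi$ is obtuse, and so $|x-y|\ge|z-y|$. The distance from $z$ to the line through $x$ and $y$ is then
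\[
\frac{|z-x||z-y|\sin\varphi}{|x-y|}\les\kappa s .
\]
Thus $\{z\in\cA:|\nabla\rho|\le s\}$ has measure $\les\kappa s$. The same is trivially true for $s>1$, and \eqref{sublevel} follows.

The first term of \eqref{ABsplit} contributes $\int e^{i\lambda\rho}b\,dz$, where
\[
b=e^{i\alpha\vartheta(x,z)}g(\lambda|z-x|)F_y(z).
\]
This function is smooth except for a jump across one radial segment. By \eqref{free} and \eqref{source}, both its supremum and its total variation are $\les(\kappa\la y\ra)^{-1/2}$. Put $Q=1+\kappa\lambda|\nabla\rho|^2$, so that $|Q|\approx1+\kappa|\lambda||\nabla\rho|^2$. Integrate by parts once, using
\[
e^{i\lambda\rho}=Q^{-1}(1-i\kappa\nabla\rho\cdot\nabla)e^{i\lambda\rho}.
\]
We have $|\operatorname{div}(\kappa Q^{-1}\nabla\rho)|\les|Q|^{-1}$ and $|\kappa Q^{-1}\nabla\rho|\les(\kappa/|\lambda|)^{1/2}$. With \eqref{sublevel} we obtain
\[
\Big|\int e^{i\lambda\rho}b\,dz\Big|\les|e^{i\lambda(|x|+|y|)}|\Big(\frac\kappa{|\lambda|}\Big)^{1/2}(\kappa\la y\ra)^{-1/2},
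\]
which is the required bound.

The second term of \eqref{ABsplit} contributes $e^{i\lambda|x|}\int e^{i\lambda\rho_0}b_0\,dz$. Here $\rho_0=|z|+|z-y|$, and $b_0=DF_y$ satisfies $|b_0|+|\partial_rb_0|\les\la y\ra^{-1/2}$. Let $p=\partial_r\rho_0$. Then
\[
p=\tfrac12|\nabla\rho_0|^2,\qquad \partial_rp=\frac{p(2-p)}{|z-y|}=O(p).
\]
Integrate by parts once in $|z|$, using $e^{i\lambda\rho_0}=(1+\lambda p)^{-1}(1-i\partial_r)e^{i\lambda\rho_0}$. This bounds the contribution by a constant times
\[
|e^{i\lambda(|x|+|y|)}|\,\la y\ra^{-1/2}\int_\cA\frac{dz}{1+|\lambda|p}.
\]
The last integral is $\les|\lambda|^{-1/2}$, by \eqref{sublevel} with $x$ replaced by $0$.
\end{proof}

\subsection{Dispersive estimate for the high energy part}

\begin{proof}[Proof of Proposition~\ref{structure}]
Keep $x$ fixed. For $\Im\lambda>0$ we have $P(\cdot,y)\in L^2$, so \eqref{param} implies
\begin{equation}\label{RPE}
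R(\lambda)(x,y)=P(x,y)-\int_\Omega R(\lambda)(x,z)E(z,y)\,dz .
\end{equation}
First let $y$ range over $\Omega$, and regard \eqref{RPE} as an equation for $R(\lambda)(x,\cdot)\in L^2(\Omega)$. By Lemma~\ref{error}, the kernel $E$ on $\Omega\times\Omega$ has Hilbert--Schmidt norm $O(|\lambda|^{-1/2})$, uniformly in $x$. Choose $\lambda_1$ so large that this norm is at most $1/2$ on $\Sigma$. The Neumann series then continues $R(\lambda)(x,\cdot)$ analytically to $\Sigma$, and
\[
\|R(\lambda)(x,\cdot)\|_{L^2(\Omega)}\le2\|P(x,\cdot)\|_{L^2(\Omega)}\les|e^{i\lambda|x|}| .
\]
The last inequality follows by taking absolute values in \eqref{free}, \eqref{ABsplit} and \eqref{source}.

Now let $|y|\ge|x|$. By Lemma~\ref{error}, the integral in \eqref{RPE} is analytic in $\Sigma$ and is $\les|e^{i\lambda(|x|+|y|)}|(|\lambda|\la y\ra)^{-1/2}$. Finally,
\[
P(x,y)=c_1w_y(x)+c_2R_\alpha(\lambda)(x,y)-(1-\eta_0(x))R_\alpha(\lambda)f_y(x)
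\]
with $c_1=\eta(x)$ and $c_2=(1-\eta_0(x))(1-\eta(y))$. The last term is covered by Lemma~\ref{kirchhoff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{high}]
Put $\tilde\chi(\lambda)=\chi(\lambda/\Lambda)-\chi(\lambda/\lambda_1)$. It is enough to bound
\[
\frac1{\pi i}\int_0^\infty e^{-it\lambda^2}\lambda\,\tilde\chi(\lambda)\big[(H-\lambda^2-i0)^{-1}-(H-\lambda^2+i0)^{-1}\big](x,y)\,d\lambda
\]
uniformly in $x$, $y$ and $\Lambda\ge2\lambda_1$. Taking adjoints exchanges $x$ with $y$ and $t$ with $-t$, so we may assume that $|x|\le|y|$.

The kernel of $(H-\lambda^2+i0)^{-1}$ is the complex conjugate of the kernel of $R(\lambda)$ for the vector potential $-A$. We apply Proposition~\ref{structure} to both $A$ and $-A$. The explicit terms add up to
\[
c_1e^{i\Phi(x,y)}\big[e^{it\Delta}\tilde\chi(\sqrt{-\Delta})\big](x,y)+c_2\big[e^{-itH_\alpha}\tilde\chi(\sqrt{H_\alpha})\big](x,y),
\]
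which is $O(|t|^{-1})$ by Lemma~\ref{AB}(a). There remain two integrals
\[
\int e^{-it\lambda^2\pm i\lambda(|x|+|y|)}b(\lambda)\,d\lambda,
\]
where $b$ is supported in $\lambda\ge\lambda_1$. By Cauchy's inequalities, $|b^{(j)}(\lambda)|\les(\lambda/\la y\ra)^{1/2}$ for $j\le2$.

Let $\lambda_*=\pm(|x|+|y|)/(2t)$, and split $b$ smoothly into pieces supported in $|\lambda-n|\le1$, where $n\geq19$ is an integer. If $|n-\lambda_*|\le3$, then $n\les\la y\ra/|t|$. Van der Corput's lemma bounds such a piece by $|t|^{-1/2}(n/\la y\ra)^{1/2}\les|t|^{-1}$. If $|n-\lambda_*|>3$, then $n/\la y\ra\les_T|n-\lambda_*|$ for $|t|\ge T$. Two integrations by parts bound such a piece by $C_T\,t^{-2}|n-\lambda_*|^{-3/2}$. Summation over $n$ completes the proof.
\end{proof}

\section{The Pauli operator}

\begin{proof}[Proof of Corollary~\ref{C3}]
Let $Q=\Pi_1+i\Pi_2$. The operator $\mathcal P$ is the direct sum of $Q^*Q=\Pi^2-B$ and $QQ^*=\Pi^2+B$, and Theorem~\ref{T2} applies to each summand. We determine the orders by the argument of Aharonov and Casher \cite{AC}.

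Let $\psi$ be a bounded solution of $Q^*Q\psi=0$. For $r\ge 1$ a mode with $\nu_m=0$ is annihilated by $\Pi$, so $|\Pi\psi|=O(r^{-1-c})$ for some $c>0$. Integration by parts over large discs then gives $Q\psi=0$.

Pass to the gauge $A=(-\partial_2F,\partial_1F)$, where $F=\frac1{2\pi}\log|\cdot|*B$. In this gauge $Q=-2ie^{-F}\partial_{\bar z}e^F$, with $z=x_1+ix_2$. Hence $\psi=e^{-F}p(z)$ with $p$ entire. Since $F=\alpha\log r+O(r^{-1})$, a nonzero function of this form is bounded exactly when $p$ is a polynomial of degree $j\le\alpha$. Its order is then $\alpha-j$. In the same way, the bounded solutions of $QQ^*\psi=0$ are the functions $e^F\overline{p(z)}$ with $p$ of degree $j\le-\alpha$, and their order is $-\alpha-j$.

The orders that occur for $\mathcal P$ are therefore $|\alpha|-j$, where $j$ is an integer and $0\le j\le|\alpha|$. The least value of $\big||\alpha|-j-1\big|$ is $\operatorname{dist}(|\alpha|,\{1,2,3,\dots\})$, and it equals $1$ only for $\alpha=0$.
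\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} Y.~Aharonov, A.~Casher, \emph{Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field}, Phys. Rev. A 19 (1979), 2461--2462.

\bibitem{BK} M.~Beceanu, H.~Kwon, \emph{Decay estimates for Schr\"odinger's equation with magnetic potentials in three dimensions}, preprint, 2024.

\bibitem{CMY} H.~Cheng, C.~Miao, X.~Yao, \emph{Endpoint mapping properties of wave operators for two-dimensional Schr\"odinger operators}, arXiv:2608.30602.

\bibitem{CDY} T.~J.~Christiansen, K.~Datchev, M.~Yang, \emph{Low energy resolvent asymptotics of the multipole Aharonov--Bohm Hamiltonian}, preprint, 2024.

\bibitem{CN} H.~D.~Cornean, G.~Nenciu, \emph{On eigenfunction decay for two dimensional magnetic Schr\"odinger operators}, Comm. Math. Phys. 192 (1998), 671--685.

\bibitem{DZ} S.~Dyatlov, M.~Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

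\bibitem{EG} M.~B.~Erdo\u gan, W.~R.~Green, \emph{Dispersive estimates for Schr\"odinger operators in dimension two with obstructions at zero energy}, Trans. Amer. Math. Soc. 365 (2013), 6403--6440.

\bibitem{ES} M.~B.~Erdo\u gan, W.~Schlag, \emph{Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: I}, Dyn. Partial Differ. Equ. 1 (2004), 359--379.

\bibitem{FFFP} L.~Fanelli, V.~Felli, M.~A.~Fontelos, A.~Primo, \emph{Time decay of scaling invariant electromagnetic Schr\"odinger equations on the plane}, Comm. Math. Phys. 337 (2015), 1515--1533.

\bibitem{FZZ} L.~Fanelli, J.~Zhang, J.~Zheng, \emph{Dispersive estimates for 2D-wave equations with critical potentials}, Adv. Math. 400 (2022), 108333.

\bibitem{JN} A.~Jensen, G.~Nenciu, \emph{A unified approach to resolvent expansions at thresholds}, Rev. Math. Phys. 13 (2001), 717--754.

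\bibitem{Kov1} H.~Kova\v r\'ik, \emph{Resolvent expansion and time decay of the wave functions for two-dimensional magnetic Schr\"odinger operators}, Comm. Math. Phys. 337 (2015), 681--726.

\bibitem{Kov2} H.~Kova\v r\'ik, \emph{Spectral properties and time decay of the wave functions of Pauli and Dirac operators in dimension two}, Adv. Math. 398 (2022), 108244.

\bibitem{Sch} W.~Schlag, \emph{Dispersive estimates for Schr\"odinger operators in dimension two}, Comm. Math. Phys. 257 (2005), 87--117.

\bibitem{Sto} P.~\v S\v tov\'i\v cek, \emph{The Green function for the two-solenoid Aharonov--Bohm effect}, Phys. Lett. A 142 (1989), 5--10.

\bibitem{Wat} G.~N.~Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge Univ. Press, 1944.

\bibitem{Yaj} K.~Yajima, \emph{Schr\"odinger evolution equations with magnetic fields}, J. Analyse Math. 56 (1991), 29--76.

\end{thebibliography}

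\medskip
\noindent\emph{Correction.} In the bound on $\omega$ for $|v|\le1$ in the proof of Lemma~\ref{AB}, the numerator should read $|v|+\delta$.

\end{document}
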